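\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathfrak B}
\newcommand{\m}{\mathfrak m}
\newcommand{\cob}{\operatorname{cob}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rot}{\operatorname{Rot}}

\title[Robust absence of closed minimizers]{Metrics whose stable norm is robustly not attained, and Ma\~n\'e's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed manifold of sufficiently large dimension carries a nonempty open set of smooth Riemannian metrics for which no closed geodesic realizes the stable norm of its homology class.

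We show that it also carries a nonempty open set of Tonelli Lagrangians without periodic minimizing measures. This set is open under all perturbations of the Lagrangian. In particular, Ma\~n\'e's conjecture fails in the $C^\infty$ topology, and it fails even for geodesic flows.

Both results come from a discrete action functional that reproduces itself under renormalization and corrects its own errors.
\end{abstract}

\maketitle

\section{Introduction}
In this section we state the two theorems, recall what was known about each, and outline their common proof.

\subsection{Closed geodesics and the stable norm}
Let $(M,g)$ be a closed connected Riemannian manifold. The \emph{stable norm} $\|h\|_g$ of $h\in H_1(M;\R)$ is the infimum of the masses of the real cycles representing $h$. A closed curve $\gamma$ has length at least $\|[\gamma]\|_g$. Equality makes it an action-minimizing periodic orbit in the sense of Mather \cite{Mather}.

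\begin{theorem}\label{thm:metric}
There are integers $N_0,k_0$ such that every closed manifold of dimension at least $N_0$ has a smooth metric $g_0$ with the following property. If $g$ is a smooth metric sufficiently $C^{k_0}$-close to $g_0$, then every nonconstant closed curve $\gamma$ satisfies
\[\operatorname{length}_g(\gamma)>\|[\gamma]\|_g.\]
\end{theorem}

For example, on $S^1\times S^{N_0-1}$ there is an open set of metrics for which no nontrivial deck transformation has an axis.

On the two-torus, the shortest closed geodesics of every class realize the stable norm \cite{Hedlund}. In higher dimensions few classes need be realized, as Hedlund's examples show; see \cite{Bangert,BIK}. Those examples still have some closed minimizers. Isolated metrics without any can be built from flows without closed orbits. The content of Theorem \ref{thm:metric} is that no small perturbation creates one, in any homology class.

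\subsection{Lagrangian dynamics}
Ma\~n\'e conjectured that, for a Tonelli Lagrangian $L$ and a generic smooth potential $V$, the minimizing measure of $L+V$ is carried by a periodic orbit or an equilibrium \cite{Mane}; see \cite{CI,Massart} for the various formulations.

\begin{theorem}\label{thm:mane}
Every closed manifold of dimension at least $N_0$ has a smooth Tonelli Lagrangian $L_*$ with the following property. If a smooth Tonelli Lagrangian is sufficiently $C^{k_0}$-close to $L_*$ on a certain compact set, then none of its minimizing measures is carried by a periodic orbit or an equilibrium.
\end{theorem}

The perturbations include small potentials and small closed one-forms. So the conjecture fails in the $C^k$ topology for $k_0\le k\le\infty$, as does its weak form, which allows a generic cohomology class. By Theorem \ref{thm:metric}, it also fails when the Lagrangian and its perturbations are Riemannian.

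The positive results closest to ours concern the $C^2$ topology. Figalli and Rifford closed Aubry sets under regularity assumptions on critical subsolutions \cite{FR}. Contreras proved the $C^2$ conjecture on surfaces \cite{Contreras}, using \cite{CFR}, and a recent preprint proves it in all dimensions \cite{C2}. On the negative side, Huang, Jenkinson, Xu and Zhang found shift spaces on which typical periodic optimization fails \cite{HJXZ}. There the underlying dynamics is fixed, whereas here it moves with the perturbation.

\subsection{Renormalization}
A curve of small action in our example applies a sequence of simple maps, which we call letters, to a point of $\R^d$. The letters are forced to group into long words. On a smaller scale these words act as the same letters again, so the argument repeats. A closed minimizer would have a period divisible by arbitrarily large numbers.

A perturbation adds an error to each letter, and the words must cancel these errors. A separation argument shows that suitable loops cancel every error except a coboundary, a constant, and a uniform divergence. The first two are harmless. The third is removed by a feedback that uses the kinetic energy.

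Renormalization as a source of prescribed dynamics appears in Turaev's universal maps \cite{Turaev}. Self-simulation with error correction is due to G\'acs \cite{Gacs}; see also \cite{DRS}. We also borrow the averaging of systematic errors over a group \cite{VK} and arithmetic by commutators \cite{BC}.

\subsection{Other remarks}
The numbers $N_0$ and $k_0$ are very large, and we do not estimate them. The proof says nothing about low dimensions or low regularity.

\section{Reduction to a discrete problem}
\subsection{Setting}
Throughout, $n$ is a large power of $2$. A quantity is \emph{moderate} if it is at most $n^{O(1)}$ with an absolute exponent. We fix negative powers $\eta,\delta,\zeta$ of $n$, in this order. Each is smaller than all the powers of the preceding parameter that occur below, the one preceding $\eta$ being $1/n$. Then we fix a large dimension $d$, then a large integer $k$, and finally we let $n\to\infty$. Constants $C$ may depend on everything except $n$.

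We write $X\lesssim Y$ for $X\le\eta^{-O(1)}Y$, and $X\approx Y$ if also $Y\lesssim X$. A term is \emph{negligible} if it is $O(n^{-k}\delta^{-O(1)})$ in $C^k$. We take $k$ so large that this is much less than $\zeta$. Put
\[\Lambda=n^{96},\qquad f=\eta^2.\]
One coordinate of $\R^d$ is called $b$.

\begin{definition}
A \emph{gate} $\gamma=(g,u)$ is a volume-preserving diffeomorphism $g$ of $\R^d$ together with a \emph{potential} $u\colon\R^d\to\R$. It acts on $\R^d\times\R$ by $(x,a)\mapsto(g(x),a+u(x))$. Words in gates are read from left to right. A gate \emph{avoids} a coordinate if it neither changes it nor depends on it.

A \emph{kick} with \emph{error} $E(x,p,\xi,\xi')$, where $\xi,\xi'\in[-1,1]$, is the cost function
\[\tfrac12(\xi^2+\xi'^2)+\sup_{|p|\le1}\big[p\cdot(x'-x)+E(x,p,\xi,\xi')\big].\]
Errors pull back by $\gamma^*E(x,p)=E\big(g(x),Dg(x)^{-T}(p+du(x))\big)$.
\end{definition}

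The error $\varphi-v\cdot p$ displaces $x$ by $v$ at the cost $\varphi$. The part of $E$ that vanishes to second order at $p=0$ is its \emph{compliance}; it plays the role of an inverse mass.

Sections \ref{sec:cancel} and \ref{sec:subst} construct a finite alphabet $\A$ of gates $\alpha=(g_\alpha,u_\alpha)$ with $u_\alpha\in\{0,\pm fx_1\}$, and a linear functional $\m$. For each \emph{type} $i\in\Z/4$ they also construct:
\begin{itemize}
\item diffeomorphisms $\Phi_\alpha$ of $\R^d$, and \emph{cores} $K_\alpha\subset\{|x|\le\Lambda/2\}$ on which $\Phi_\alpha=g_\alpha$;
\item for each letter $\beta$ of type $i+1$, a word $\sigma(\beta)$ in letters of type $i$, of moderate length $P=P_i$;
\item a number $c_i$ and a function $\chi_i=1+O(1/n)$, with $c_0=\delta$ and $c_1,c_2,c_3\approx\delta^{3/2}$.
\end{itemize}

\begin{definition}\label{def:system}
A \emph{system of type $i$} is a family of costs $h_\alpha(x,\xi;x',\xi')$ of the following form. For $x\notin K_\alpha$,
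\[h_\alpha=\tfrac12(\xi^2+\xi'^2)+\min(|x'-\Phi_\alpha(x)|,1)-\eta.\]
For $x\in K_\alpha$, it is the cost of a kick from $x$ to $g_\alpha^{-1}(x')$, plus $u_\alpha(g_\alpha^{-1}(x'))$. The error of this kick is
\[E_\alpha=-\tfrac12\nu c_i\,\alpha^*\big(\chi_i(x/\Lambda)p_b^2\big)+(\varphi_\alpha-v_\alpha\cdot p)+(\tilde\varphi_\alpha-\tilde v_\alpha\cdot p)+\Gamma_\alpha+Z_\alpha.\]
Here $\nu$ is a constant. The terms $\varphi_\alpha,v_\alpha$ are polynomials of degree less than $k$ in $x/\Lambda$, measured by their coefficients. They satisfy $\m(\varphi,v)=0$, and $\dv v_\alpha$ differs by at most $\Delta$ from a constant $\tau$ independent of $\alpha$.

The other terms are measured in $C^k$ in the variables $(x/n^2,p,\xi,\xi')$. The functions $\tilde\varphi_\alpha,\tilde v_\alpha$ depend only on $x$. The term $\Gamma_\alpha(x,p)$ is a compliance of norm at most $\eta c_i$, and $Z_\alpha$ is arbitrary of norm at most $\zeta$. The remaining bounds are:
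\[\begin{array}{c|ccccccc}
i&\varphi&v&\tilde\varphi&\tilde v&\Delta&|\tau|&|\nu-1|\\\hline
0&\delta^{0.38}&\delta^{0.68}&\delta^{1.05}&\delta^{1.05}&\eta^{3/2}\delta&\eta^{3/4}\delta&\eta^{1/3}\\
1&f&\delta^{3/4}&\delta^{3/4}&\delta^{3/2}&\eta\delta&\eta^{3/4}\delta&\eta^{1/2}\\
2&\delta^{1/4}&\delta^{3/4}&\delta&\delta^{3/2}&\delta^{3/2}&\eta^{3/4}\delta&\eta^{1/2}\\
3&\delta^{1/2}&\delta&\delta^{3/2}&\delta^{3/2}&\delta^{3/2}&\eta^{3/4}\delta&\eta^{1/2}
\end{array}\]
Row $0$ is exact. In the other rows, pure powers of $\delta$ are meant in the sense of $\lesssim$, and the other entries up to moderate factors. These factors are the ones that Section \ref{sec:renorm} produces successively from row $0$.
\end{definition}

A \emph{path} is a sequence $(\alpha_j,x_j,\xi_j)$ with $|x_j|\le2\Lambda$ and $|\xi_j|\le1$. A step is \emph{stationary} if it starts in the core and the supremum is attained at some $|p|<1$. It is a \emph{defect} if $|x_{j+1}-\Phi_{\alpha_j}(x_j)|>\varepsilon_0$, where $\varepsilon_0$ is given by the next proposition.

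\subsection{Absence of closed minimizing paths}
We will need two propositions, proved in Sections \ref{sec:forcing} and \ref{sec:renorm}. Regular paths are defined in Section \ref{sec:forcing}.

\begin{proposition}\label{prop:forcing}
There is $\varepsilon_0$, with $1/\varepsilon_0$ moderate, such that a path without defects splits into regular paths spelling words $\sigma(\beta)$, after at most $CP$ steps are discarded at each end. A closed path splits with nothing discarded.
\end{proposition}

\begin{proposition}\label{prop:renorm}
For every system $h$ of type $i$ there are a system $h'$ of type $i+1$, numbers $\kappa\ge2$ and $|\lambda|\le\kappa\eta$, a function $|w|\le\eta$, and a change of variables $X=(x,\xi)\mapsto\bar X$ with the following properties. Every regular path spelling $\sigma(\beta)$ with all $|\xi_j|\le4\zeta$ satisfies
\[\kappa\Big(\sum_jh_{\alpha_j}(X_j;X_{j+1})+w(X_P)-w(X_0)\Big)\ge h'_\beta(\bar X_0;\bar X_P)+\lambda.\]
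Every stationary step of $h'$ comes from a path of stationary steps for which equality holds.
\end{proposition}

\begin{theorem}\label{thm:discrete}
For every system $h$ of type $0$ there is $|\lambda_0|\le\eta$ such that, for the costs $h-\lambda_0$,
\begin{enumerate}
\item every path costs at least $-\eta^{1/2}$;
\item every closed path has positive cost;
\item there are arbitrarily long paths of stationary steps that cost at most $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Iterate Proposition \ref{prop:renorm}, and let $\kappa_{(j)},\lambda_{(j)},P_{(j)}$ be the numbers at the $j$-th iteration. The recursion $\lambda_{j+1}=\kappa_{(j)}P_{(j)}\lambda_j-\lambda_{(j)}$ has a solution with all $|\lambda_j|\le\eta$, obtained by solving it backwards. After we subtract $\lambda_j$ from the $j$-th system, the proposition holds with $\lambda=0$.

We prove (1) and (2) for all these systems at once, by induction on the length. Replacing a value $|\xi_j|>4\zeta$ by $0$ lowers the cost, so we may assume there is none. Every step costs at least $-2\eta$, and a defect costs at least $\varepsilon_0/C$.

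By the two propositions and the induction hypothesis, a stretch without defects costs at least $-CP\eta-\eta^{1/2}/2\ge-\eta^{1/2}$. Since $\varepsilon_0\gg\eta^{1/2}$, this proves (1). It also proves (2) for closed paths with a defect. A closed path without defects costs at least $1/\kappa$ times a shorter closed path of the next system, which completes (2).

For (3), take a stationary step of the $j$-th system with $p=\xi=\xi'=0$ and expand it $j$ times.
\end{proof}

\subsection{From paths to curves}
A \emph{tube} in a manifold $M$ of dimension $d+2$ is an embedded product of $\R/\Z$, with coordinate $\theta$, and a closed ball.

\begin{proposition}\label{prop:tubes}
Let $\mathcal T_j$ be finitely many disjoint tubes, and let $\omega_j$ be one-forms equal to $d\theta$ on $\mathcal T_j$ and to zero on the other tubes. There is a metric $g_0$ with the following property. Let $F$ be a positively homogeneous function on $TM$ that is smooth and sufficiently $C^{k+2}$-close to $|\cdot|_{g_0}$ near the unit bundle. Then there are $\ell_j^\pm\in[0.9,1.1]$ such that:
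\begin{enumerate}
\item for arbitrarily large $m$, some closed curve of degree $\pm m$ in $\mathcal T_j$ has $\int F\le m\ell_j^\pm+C$;
\item for every choice of signs, every nonconstant closed curve satisfies $\int F>\int\omega$, where $\omega=\sum_j\pm\ell_j^\pm\omega_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A time-periodic Lagrangian.} Number the letters $\alpha=1,2,\dots$. On $\R^d\times\R$, with time $\theta$, let
\[L_0=\tfrac12|\dot x-Y|_A^2+\tfrac\varepsilon2\dot\xi^2+\mathcal U.\]
The potential $\mathcal U$ contains $\xi^2/2\varepsilon$, cut off to a small neighborhood of $\theta=0$. It also contains a term $\Omega(\xi)/\varepsilon$, cut off to a small neighborhood of $\theta\in[\frac14,\frac34]$. Here $\Omega=(\xi-100\alpha)^2$ for $|\xi-100\alpha|\le40$, and $\Omega\ge1000$ elsewhere.

On the \emph{channel} $|\xi-100\alpha|\le20$, three things happen in successive subintervals of $[\frac14,\frac34]$:
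\begin{itemize}
\item $\mathcal U$ contains, with total weight $1$, the function $u_\alpha(x)$ and a nonnegative wall that vanishes for $|x|\le\Lambda$ and exceeds $100$ for $|x|\ge3\Lambda/2$;
\item $Y$ generates an isotopy from the identity to $\Phi_\alpha$;
\item $A^{-1}$ has the extra $bb$-entry $\delta\chi_0(x/\Lambda)$, with total weight $1$.
\end{itemize}
Otherwise $Y=0$ and $A^{-1}=\varepsilon I$. We cut off $u_\alpha$, $\chi_0$ and $Y$ far away, keeping $\mathcal U\ge-\eta$.

Call a curve over $\theta\in[0,1]$ \emph{good} if it starts in $|x|\le2\Lambda$, has $|\xi|\le1$ at both ends, and stays in one channel during $[\frac14,\frac34]$. For small $\varepsilon$, any other curve has action at least $1/3$. A good curve has action greater than the cost prescribed off the cores in Definition \ref{def:system}.

For $x\in K_\alpha$, minimize the action minus $p\cdot g_\alpha^{-1}(x')+u_\alpha(g_\alpha^{-1}(x'))$ over the good curves in channel $\alpha$ with given $x,\xi,\xi'$. The minimizer is unique and nondegenerate. The value equals $\frac12(\xi^2+\xi'^2)-p\cdot x+E_\alpha$. As $\varepsilon\to0$, $E_\alpha$ converges in $C^k$ to $-\frac12\delta\,\alpha^*(\chi_0p_b^2)$ plus a term $O(\delta^2|p|^3)$. Fix $\varepsilon$ small. Then the action of good curves is bounded below by a system of type $0$, with equality attained on stationary steps, and with room to spare in $Z_\alpha$.

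\emph{The metric.} Restrict $(x,\xi)$ to a large ball, and arrange that $Y=0$ and $\mathcal U\ge200$ on an outer layer so thick that crossing it has action at least $20$. On each tube put
\[g_0=(1+2\varepsilon'\mathcal U)\,d\theta^2+\varepsilon'\big(|dx-Y\,d\theta|_A^2+\varepsilon\,d\xi^2\big).\]
Extend $g_0$ to $M$ so that the forms $\omega$ have norm at most $1-100\varepsilon'$ outside the tubes. At unit speed,
\[\frac{1-\dot\theta}{\varepsilon'}=\frac{(\dot\theta-1)^2}{2\varepsilon'}+\mathcal U\dot\theta^2+\tfrac12|\dot x-Y\dot\theta|_A^2+\tfrac\varepsilon2\dot\xi^2.\]
As $\varepsilon'\to0$, arcs on which this has bounded integral converge to graphs over $\theta$, and the action is lower semicontinuous in the limit. For such graphs the integrand is $(\sqrt{1+2\varepsilon'L_0}-1)/\varepsilon'$, a regular perturbation of $L_0$. So the lower bounds and the nondegenerate minimizers above persist for small $\varepsilon'$, and then for $F$ close to $|\cdot|_{g_0}$.

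Thus $(F\mp d\theta)/\varepsilon'$ determines a system of type $0$ for each tube and orientation. Put $\ell_j^\pm=1+\varepsilon'\lambda_0$. Theorem \ref{thm:discrete}(3) gives (1).

\emph{Proof of (2).} Call $\int(F-\omega)/\varepsilon'$ the \emph{excess}. It is at least $-C\eta$ per unit length. An arc of length $2$ with excess at most $10$ stays in one tube and advances $\pm\theta$ by almost $2$.

Run through a closed curve infinitely often, and cut it greedily. From a point with $\theta\in\Z$, go to the first time at which $\pm\theta$ has increased by $1$, unless the next arc of length $2$ has excess above $10$. In that case remove arcs of length $2$ until one has excess at most $10$, and follow that one to $\theta\in\Z$.

By Theorem \ref{thm:discrete}(1), a run of good pieces has excess at least $-2\eta^{1/2}$. Each interruption contributes at least $1/4$. If the runs have bounded length, the mean excess is therefore positive. Otherwise the curve lies in one tube and the cutting times become periodic, so Theorem \ref{thm:discrete}(2) applies.
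\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Choose tubes whose central circles $\gamma_j$ form a basis of $H_1(M;\R)$, and dual closed forms $\omega_j$. Take $F=|\cdot|_g$. If $[\gamma]=\sum a_j[\gamma_j]$, choose the signs of the $a_j$. By (1), $\|[\gamma]\|_g\le\sum|a_j|\ell_j^\pm=\int_\gamma\omega$. By (2), this is less than the length of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mane}]
Take one tube and put $L_*=\frac12|v|_{g_0}^2-\omega_1(v)$. Let $L$ be close to $L_*$ on $\{|v|\le3\}$. For $e\in[\frac14,1]$ write
\[\min_{t>0}t\big(L(q,v/t)+e\big)=\sqrt{2e}\,F_e(q,v)-\omega_1(v).\]
Proposition \ref{prop:tubes} applies to $F_e$. If $\sqrt{2e}\,\ell_1^+<1$, some closed curve has negative $(L+e)$-action. Otherwise all closed curves, including the constant ones, have positive action.

Hence Ma\~n\'e's critical value lies in $[\frac14,1]$, and the second alternative holds there. A periodic orbit or equilibrium carrying a minimizing measure would have zero action at that value \cite{CI}.
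\end{proof}

\section{Cancellation of errors}\label{sec:cancel}
\subsection{Setting}
The substitution is a composition of six \emph{stages}. Stage $j$ spells each letter of an alphabet $\A_{j+1}$ as a word $\sigma_j$ in $\A_j$. We have $\A_1=\A$, and $\A_7$ is a rescaled copy of $\A$. The scales are
\[r_7=n^3,\qquad\ell_j=nr_{j+1},\qquad t_j=n\ell_j,\qquad r_j=L_jt_j,\]
with $(L_1,\dots,L_6)=(n^{10},n^{22},n^{46},n,n,1)$. Thus $\ell_6=n^4$ and $r_1=\Lambda/n$.

The coordinates of $\R^d$ are ten \emph{spare} ones $x_1,\dots,x_{10}$, the coordinate $b$, many \emph{ballast} coordinates, the \emph{control} coordinates, and a \emph{mirror} copy of the control coordinates. Additional dimensions can always be added to the ballast. The control coordinates form \emph{blocks}. Each block belongs to one stage and consists of a \emph{clock} and two \emph{guards}. Each stage has so many blocks that every gate considered below avoids one of them.

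The basic gates are
\[T_i(t)\colon x_i\mathrel{+}=t,\qquad E_{ij}(t)\colon x_i\mathrel{+}=tx_j,\qquad Q\colon x_1\mathrel{+}=\frac{x_2x_3}{n^6\Lambda},\]
and $F$, the identity with potential $fx_1$.

Let $j\le3$ and $U_j=r_j/n$. The \emph{gate letters} of $\A_j$ are the products $\gamma T_m(\pm U_j)$, where $\gamma$ is one of $\mathrm{id}$, $T_i(\pm U_j)$, $E_{il}(\pm\frac12)$, $Q^{\pm1}$, $F^{\pm1}$ and avoids $x_m$, with $m\in\{4,5,6\}$. The other letters are \emph{ticks}, which translate a two-dimensional clock. We write $\mathbf F=FT_4(U_j)$ and $\mathbf T=T_4(U_j)$.

The word of the $m$-th letter $\beta\in\A_{j+1}$ uses the first block that $\beta$ avoids. Its clock goes around the triangle with vertices $0$, $r_j(1,2m)$, $r_j(1,2m+1)$. Each side consists of $L_j$ \emph{steps}. A step is a tick private to that side, possibly preceded by a gate letter avoiding the block. Gate letters occur only in the middle third of a side. Their product is the identity on the first two sides and $\beta$ on the third, up to a constant potential.

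We measure $x$ in units $U_j$ and $a$ in units $fU_j$. Then $Q^J$ is the map $x_1\mathrel{+}=x_2x_3$, where $J=L_j/n^2$. The identity $[E_{il}(s),E_{lm}(t)]=E_{im}(\pm st)$, applied with repeated halving of the exponent, spells $E_{il}(2^{-s})$ and $T_i(2^{-s})$ in $O(s^2)$ letters with bounded prefixes. Hence bounded volume-preserving affine maps can be spelled, to any polynomial accuracy, in $(\log n)^C$ letters. So can monomial potentials of bounded degree and size, with $CJ$ more letters. All letters of $\A_{j+1}$ will be of these kinds, or $Q$ times a translation.

In this section an \emph{error} is a polynomial vector field $e=v+(\varphi+\mu a)\partial_a$ with $\mu$ constant. The pullback of $v+\varphi\partial_a$ agrees with that of $\varphi-v\cdot p$. If the letters have errors $e_\alpha$, the error of a word is
\[\sum_l(\alpha_1\cdots\alpha_{l-1})^*e_{\alpha_l}.\]
The \emph{coboundary} of $W$ is $\cob W(\gamma)=\gamma^*W-W$. Let $\B$ be the space of fields $b\,\psi(x)\partial_b$. Every vector field is uniquely the sum of a divergence-free field and an element of $\B$.

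\begin{proposition}\label{prop:cancel}
The first three stages can be chosen so that all letters of $\A_4$ expand to words of one length $L_*$ and the following holds. Let the letters of $\A_1$ have errors $v_\alpha+\varphi_\alpha\partial_a$, of degree less than $k$ and size at most $1$, with $\dv v_\alpha=\tau$. Then on $|x|\le Cr_4$ the error of $\gamma=(g,u)\in\A_4$ is
\[\cob W(\gamma)+L_*\tau\,b\partial_b+(\mathrm{const}_\gamma+\m u)\partial_a\]
plus a negligible term. Here $W$ and the number $\m$ depend linearly on the errors, and $W$ has constant divergence and no $a\partial_a$ term.

Up to moderate factors, the vector part of $W$ is bounded by $|v|$, while its potential part and $f\m$ are bounded by $|\varphi|+f|v|$. If $v=0$, then $\m=\partial_1(\varphi_{\mathbf F}-\varphi_{\mathbf T})(0)/f$. Changing the coefficient of a potential in $\A_4$ changes only the words of the letters containing it.
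\end{proposition}

For errors of nonconstant divergence, as in Definition \ref{def:system}, $\m$ is evaluated after removing the element of $\B$ with divergence $\dv v_\alpha-\tau$.

\subsection{Three stages}
Fix a block $Z$ with coordinates $z$. \emph{Freezing} the errors means fixing $z$, dropping the $Z$-components, and working modulo constant potentials. Only ticks will have $a\partial_a$ terms. A \emph{frozen coboundary} assigns $0$ to the ticks and $\cob W(\gamma)$ to each gate letter $\gamma$, with $Q$ counted as the identity.

\begin{lemma}\label{lem:side}
Let $\mathcal E$ be a finite-dimensional space of frozen errors, independent of $n$, containing no nonzero frozen coboundary. A side with prescribed product can be spelled with bounded prefixes and with a number of letters independent of that product, so that the following holds.

Suppose the errors have bounded degree and polynomially bounded size, and lie in $\mathcal E$ for each frozen $z$. Then on $|x|\le1/n$ the error of the side is, to any prescribed polynomial accuracy, the sum of a field with components in $Z$, a field in $\B$, a potential depending only on $z$, and a multiple of $a\partial_a$.
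\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
Call $W$ a \emph{gauge} for $Z$ if Lemma \ref{lem:side} applies to $e-\cob W$. This is the case if $W$ is computed from $e$, for each fixed $z$, by a left inverse of the frozen coboundary map.

The coefficient $\mu(z)$ of $a\partial_a$ in $W$ is always chosen last, by comparing the coefficients of $x_1$ in the potentials of $\mathbf F$ and $\mathbf T$. The multiples of $a\partial_a$ left by the three sides add up to zero, since the clock returns. So $\mu$ only contributes the potential $\mu(z)u$. It remains to choose the gauges consistently for different blocks.

For a set $Y$ of non-spare coordinates, let $\pi_Y$ take the $Y$-components of a vector field and restrict a potential to the $Y$-subspace. No nonzero polynomial field and no nonconstant potential is invariant under the affine gates. So there is a linear map $w_Y$ with $w_Y(\cob W)=W-\pi_YW$ that treats $Y$ as parameters. It uses only the affine letters avoiding $Y$, and only their components outside $Y$. Let $Y_j$ be the union of the blocks of stage $j$, with $b$ added to $Y_1$.

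\emph{Stage 1.} Use the gauge $w_{Y_1}+\pi_{Y_1}w_Z$. Make the vector part of $w_{Y_1}$ divergence-free by adding an element of $\B$, and subtract this common coboundary from the errors of $\A_2$. They still have constant divergence. Their components lie in $Y_1$ and in the coordinates that the letter does not avoid.

\emph{Stage 2.} For potentials use $w_{Y_2}+\pi_{Y_2}w_Z$. For vector fields,
\[\pi_{Y_1}w_{Y_2}+(1-\pi_{Y_1})w_{Y_1\cup Z}\]
is a left inverse, and its second term vanishes on our errors. Add to the first term an element of $\B$ that replaces its divergence by its restriction $D$ to the $Y_2$-subspace. Call the result $W$; it does not depend on $Z$.

This is still a gauge. Indeed, a remaining frozen coboundary comes from a field $W'\in\B$ whose divergence vanishes on the $Y_2$-subspace. Also $\cob(\dv W')$ is constant for the letters avoiding $Y_2$. So $\dv W'$ depends only on $Y_2$, and $W'=0$.

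The letters used have no $Z$-components. So the vector part of the error of $\gamma\in\A_3$ is $\cob W(\gamma)$ plus the element of $\B$ with divergence $\mathrm{const}-\cob D(\gamma)$. Choose a field $q$ on the $Y_2$-subspace with $\dv q=D$. Subtract the coboundaries of $W-q$ and of the potential $w_{Y_2}$. The remaining errors have constant divergence and are \emph{local}: they involve only $Y=Y_2\cup\{b\}$ and the coordinates that the letter does not avoid.

\emph{Stage 3.} If local errors of constant divergence form a frozen coboundary, then the letters avoiding $Y$ show where it comes from. It is the sum of a field of constant divergence on the $Y$-subspace, a potential on that subspace, and a multiple of $a\partial_a$. A left inverse on this space, computed from the letters avoiding $Y_3$, is therefore a gauge for all blocks at once.

The errors do not involve $Z$. So what remains is a constant potential and an element of $\B$ with divergence $L_*\tau$. Let $\m$ be the last coefficient of $a\partial_a$.

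All prefixes are polynomial maps of bounded degree, and $Cr_{j+1}\le U_j/n$. So at each stage the errors are polynomials of bounded degree and moderate size, to the accuracy we choose. Scaling $a$ gives the bounds. The letters $\mathbf F$ and $\mathbf T$ use the same block, so for $v=0$ each stage passes on the number $\partial_1(\varphi_{\mathbf F}-\varphi_{\mathbf T})(0)$.
\end{proof}

\subsection{One side}
A \emph{loop} is a word of steps whose gates have trivial product, modulo constant potentials. We use loops that are fixed words in idle steps, letters without $Q$, and powers $Q^{\pm J}$. In these powers, each letter is followed by the inverse of its built-in translation. For a loop $r$, let $\mathcal R_r(e)$ be the limit as $n\to\infty$ of its frozen error divided by its length.

\begin{lemma}\label{lem:rigid}
If $\mathcal R_r(e)=0$ for all loops $r$, then $e$ is a frozen coboundary.
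\end{lemma}

\begin{proof}
The idle step shows that the tick has no error. The affine letters define a cocycle of $SL_m(\Z[\frac12])\ltimes\Z[\frac12]^m$ in a finite-dimensional module $V$.

We use that $H^1(SL_m(\Z),V)=0$ for $m\ge3$ and every finite-dimensional real representation $V$ \cite[Chapter IX]{Margulis}. So we may assume that the cocycle vanishes on $SL_m(\Z)$. It then vanishes on $E_{il}(\frac12)$, since $1+E_{il}(\frac12)^*$ is invertible. Its value on $T_1$ is invariant under the stabilizer of the first basis vector, so it is $\alpha\partial_1+\beta x$. A diagonal matrix conjugates $T_1$ to $T_1^2$, which forces $\beta=0$. Finally $\alpha\partial_1$ is the coboundary of $\alpha x$. So we may assume that all affine errors vanish.

Commutators of $F$ and $Q^J$ with translations are affine. Hence the values on $F$ and $Q^J$ are translation invariant, and each is a constant vector plus a linear potential. The normalized value on $Q^J$ is also invariant under the sign changes commuting with $Q$, so it is zero. This value is $\int_0^1(Q^{sJ})^*e_Q\,ds$, the image of $e_Q$ under a unipotent operator, so $e_Q=0$. The value on $F$ is invariant under the linear maps preserving $x_1$. So it is a multiple of $x_1\partial_a$, which is the coboundary of $a\partial_a$.
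\end{proof}

Let $\mathcal J^s$ be the space of $s$-jets of errors at $0$, modulo $\B$, $\partial_a$ and $a\partial_a$.

\begin{lemma}\label{lem:hull}
Let $V$ be a finite-dimensional space of errors modulo constant potentials. As $\gamma$ ranges over the words just described, not necessarily loops, the maps $e\mapsto j^s(\gamma^*e)$ have convex hull $\operatorname{Hom}(V,\mathcal J^s)$.
\end{lemma}

\begin{proof}
By the separation theorem, it suffices to show that a linear functional bounded below on these maps is zero. Commutators give all polynomial potentials and the shears $x_1\mathrel{+}=x_2^m$. Homogeneous divergence-free fields of a given degree form an irreducible $SL$-module. So the jets of the gates $\gamma=(g,u)$ are dense among all jets of gates.

Choose a basis $(v_l,\varphi_l,\mu_l)$ of $V$ in which the nonzero $v_l$ are independent, and at most one element with $v_l=0$ has $\mu_l\ne0$. The functional is
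\[\sum_l\langle\lambda_l,g^*v_l\rangle+\langle\lambda'_l,\varphi_l\circ g+\mu_lu-du\cdot g^*v_l\rangle.\]
We will use affine maps $g(x)=x_0+Ax$, and the fact that $1$, the entries of $A$, and the entries of $A^{-1}$ are linearly independent functions on $SL$.

The part linear in $u$ must vanish. Let $m$ be the highest order of the $\lambda'_l$ with $v_l\ne0$, and take $u$ homogeneous of degree $m+1$. The term linear in $A^{-1}$ is $-\sum\langle\lambda'_l,\partial_{A^{-1}v_l(x_0)}u\rangle$. By independence of the $v_l$, it vanishes only if the parts of order $m$ of these $\lambda'_l$ do. So these $\lambda'_l$ are zero, and then so is the one with $\mu_l\neq0$.

Now let $m$ be the highest order of the derivatives of $g$ that still occur. Suppose $m\ge2$. Precompose the affine map with the time-$t$ flow of a homogeneous divergence-free field $Y$ of degree $m$. The functional is affine in $t$, so its slope
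\[-\sum\langle\lambda_l,\partial_{A^{-1}v_l(x_0)}Y\rangle+\sum\langle\lambda'_l,d\varphi_l(x_0)AY\rangle\]
vanishes. The two sums vanish separately. So the top parts of the $\lambda'_l$ vanish, and the top parts of the $\lambda_l$ annihilate all divergence-free fields. They also annihilate $\B$, which contradicts the choice of $m$.

If $m=1$, the functional is linear in $(A,A^{-1})$. Its mean over the sign changes of the columns of $A$ is zero, so it is also bounded above. It is then constant along unipotent subgroups, and hence zero. The same independence argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:side}]
Cut the side into $n$ \emph{slots} of $N=nJ$ steps. Each slot of the middle third holds a loop, except the last, which holds the prescribed product. Every piece placed there is padded, with idle steps and loops of two or three translations, so that exactly half of its steps carry a gate letter.

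Along the side, the errors form a polynomial path $e(t)\in\mathcal E$, $t\in[0,1]$, of degree at most some $m$. The offset of $z$ from the clock is a parameter. Let $H_s$ be the space of linear maps from such paths to $\mathcal J^s$. Each slot has an \emph{effect} in $H_s$, and the effects add. We will make their sum $O(n^{-A})$ for given $s$ and $A$. Taylor's formula then proves the lemma.

Consider a piece $\gamma r^l\gamma^{-1}$ at time $t$, in which $r^l$ fills a quarter of the steps. Its effect per step tends to $\frac14j^s\gamma^*\mathcal R_r(e(t))$ plus a term independent of $\gamma$. By Lemma \ref{lem:rigid}, finitely many $\mathcal R_r$ are jointly injective on $\mathcal E$.

\emph{Coarse correction.} Reserve $m+1$ disjoint time intervals for each of these loops. The integrals of $\mathcal R_r(e(t))$ over them determine the path. The effects of the other slots and of the padding total at most $C_0L_j$, with $C_0$ independent of the $\gamma$ to be used.

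By Lemma \ref{lem:hull}, some finite set of $\gamma$ gives the following for large $n$. The convex hull of the possible total effects of the reserved slots covers the ball of radius $2C_0L_j$. So a convex combination of choices makes the total effect zero. By the Shapley--Folkman lemma \cite{Starr}, we may assume that all but $\dim H_s$ slots make a pure choice. Rounding those leaves a total of at most $CN$.

\emph{Fine correction.} Split $2^{m+1}$ consecutive slots into two classes with equal moments up to degree $m$ \cite{Wright}. Let $B,B'$ be two pieces as above, of half length and with the same $r$. Let $T=T_1(2^{-i})$. A \emph{switch} has two positions:
\begin{itemize}
\item $TBT^{-1}$ in the first class and $B'$ in the second;
\item $TB'T^{-1}$ in the first class and $B$ in the second.
\end{itemize}
The pieces $B,B'$ always occupy the middle half of their slot. Since the moments agree, the errors of the two positions differ by exactly $T^*-1$ applied to the total error of $B$ minus that of $B'$ over one class.

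The differences of pieces span $H_{s+1}$, and $\partial_1\colon\mathcal J^{s+1}\to\mathcal J^s$ is onto. So there is a basis $(\mathbf e_l)$ of $H_s$ for which switches change the effect by $\pm2^{-i}N(\mathbf e_l+o(1)+O(2^{-i}))$.

Before making the coarse correction, install $\log n$ switches of each kind and sign for every $i\le C\log n$. They occupy $o(n)$ slots. Start at a large constant $i$, and round at each successive scale with boundedly many switches. This reduces the total from $CN$ to $O(n^{-A})$.
\end{proof}

\section{The substitution}\label{sec:subst}
\subsection{Graphs and checks}
Each stage has a rooted directed graph with edges labelled by $\A_j$. Its first-return paths spell the words $\sigma_j(\beta)$. Each vertex has a \emph{center}. For $j\ge4$ this is the value of the clocks. For $j\le3$ we add the image of $0$ under the gate letters read so far on the current side. Each edge $e$ has a block, and $z_e$ denotes the center of its initial vertex.

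Distinct centers differ by at least $t_j/C$ in the non-guard coordinates. For $j\le3$ this holds for two reasons. Gate letters translate a spare coordinate by $U_j$. They are also used only when the clock is at distance about $nU_j$ from $0$, far beyond their own range. Similarly, distinct edges with the same label differ in the clocks of the stage, which we call the \emph{key}.

For $j\le5$, each word has a private \emph{check edge}, labelled by a translation, and the prefix before it is a translation. For $j\le3$ it is the first edge.

Let $B_r$ be a product of one-variable bumps, equal to $1$ on $[-r,r]$ and to $0$ outside $[-2r,2r]$. For $\alpha\in\A_j$, and with sums over the edges labelled $\alpha$, put
\begin{align*}
\psi_0&=1-\sum_eB_{4\ell_j}(\mathrm{key}-z_e),\\
\psi_{Z,i}&=\sum_{e\text{ with block }Z}B_{10\ell_j}(\mathrm{key}-z_e)\big(1-B_{\ell_j}(x_i-z_{e,i})\big).
\end{align*}
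Let $\Rot_{il}$ denote a rotation in a coordinate plane of $\R^3$. Let $\vartheta(\psi)$ be the $(1,3)$ entry of the commutator of $\Rot_{12}(\epsilon\psi)$ and $\Rot_{23}(\epsilon\psi)$. We choose the order and a small constant $\epsilon$ so that $\vartheta(\psi)\ge\epsilon^2\psi^2/2$ for $|\psi|\le2$.

The \emph{push} of $\psi_{Z,i}$ adds $\Lambda n^5\vartheta(\psi_{Z,i})$ to a guard of $Z$ other than $x_i$. The push of $\psi_0$ does the same in a block where $\alpha$ is used.

The \emph{check} of $\alpha$ performs all these pushes twice, in two \emph{passes}. It then performs the check of each $\beta\in\A_{j+1}$ whose check edge $e$ is labelled $\alpha$. That check is applied at $x-z_e$, with its functions multiplied by $B_{10\ell_j}(\mathrm{key}-z_e)$. Stage $6$ has no such second part. Functions with the same stage, pass, block and coordinate have disjoint supports, and we add them. So all letters of $\A$ have the same bounded list of pushes.

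Define $\Phi_\alpha$ as the check of $\alpha\in\A$ followed by $g_\alpha$.

\subsection{The upper stages}
Let $S$ be multiplication by $\Lambda$ composed with the exchange of control and mirror coordinates. The word $\sigma(\beta)$ will act as $S^{-1}\Phi_\beta S$. Its variable is denoted by $t$.

A \emph{column} consists of one block from each of the stages $4$, $5$ and $6$. Each letter of $\A_6$ is spelled within one column. Apart from translating or rescaling clocks, its gate avoids that column. This is possible because a rescaled check function reads only mirror coordinates and one further coordinate.

\emph{Stage 4} runs programs. Its clock is $t_4(m,s,l)$ with $l\in\{0,\dots,n-1\}^{400}$. The word of the $m$-th letter of $\A_5$ does the following:
\begin{itemize}
\item it raises the first coordinate to $m$ by unit steps, and raises $s$ to $1$ along its check edge;
\item it runs $l$ through a full lexicographic cycle, whose last step also raises $s$ to $2$;
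\item it raises the first coordinate to a common maximum, raises $s$ to $3$, lowers the first coordinate to $0$, and resets $s$.
\end{itemize}
Steps of $l$ without a carry may be preceded by a gate, and these gates form the \emph{program} of the letter.

The allowed gates are $T_i(\pm1)$, $E_{il}(\pm\frac12)$, $Q^{\pm1}$, and some \emph{special} gates with their inverses. The special gates are the maps halving $b$ and doubling one ballast coordinate, and the monomial potentials listed below. A monomial of degree $m$ has coefficient at most $f\Lambda^{-m}$. The size of $\A_4$ does not depend on the number of programs.

Each non-special gate is a product of commutators. So, after padding with pairs $\gamma\gamma^{-1}$, every program uses each of them exactly $n^{360}$ times.

Let $\mathcal L=\{0,\dots,n-1\}^{402}$, which contains the clock values of stage $4$. The \emph{color} of $l\in\mathcal L$ records the labels of the edges leaving that value in each block. It also records the number of carries in the lexicographic successor $l^+$. The number of colors does not depend on the number of programs.

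\emph{Stage 5} runs loops. Its clock is $t_5(m,s,l)$ with $l\in\mathcal L$, and all its letters are private to one word. A word begins by setting $m$ to its own number, along its check edge, and ends by resetting the clock. In between there is usually one letter, which performs the required gate and raises $s$. The exceptions are the \emph{rotation letters} $X^\pm$ of $\A_6$, described next.

Let $\psi$ be a check function of the next type, as a function of $t$. Then
\begin{equation}\label{eq:table}
\psi(t)=\psi_\emptyset(t)+\sum_{l\in\mathcal L}\psi_{\mathrm{color}(l)}(t-\iota l),
\end{equation}
where $\iota$ embeds $\mathcal L$ in a rescaled mirror clock. The sum is needed only for the checks of stages $4$ and $5$. In both, whether a letter labels an edge at $l$ depends only on the color of $l$.

Each $\psi_\emptyset$ and $\psi_{\mathrm{color}}$ is a signed sum, with bounded overlap, of at most $Cn^{46}$ products of boundedly many one-variable bumps of width at least $n^4/\Lambda$. \emph{These functions do not depend on the programs.} So they are defined first, then the programs, and then the coloring.

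Choose three spare coordinates $y\in\R^3$ that $\psi$ does not read. The letter $X^\pm$ applies $\Rot_{12}(\pm\epsilon\psi)$ to $y$ and advances the clock of stage $6$. Its word in stage $5$ has three parts:
\begin{itemize}
\item An opening letter divides the clock of stage $6$ by $n^5$, applies $\Rot_{12}(\pm\epsilon\psi_\emptyset)$, and raises $s$.
\item For each $l$, a letter depending only on its color applies $\Rot_{12}(\pm\epsilon\psi_{\mathrm{color}})$, translates $t$ by $-\iota(l^+-l)$, and advances $l$. The last of these also raises $s$.
\item A closing letter restores and advances the clock of stage $6$, and raises $s$.
\end{itemize}
Here and below, a contraction is compensated on unread ballast coordinates, none of which is multiplied by more than $n$.

\begin{lemma}\label{lem:program}
On $|t|\le Cn^4$, these rotations have programs of length at most $n^{350}$, with negligible error. Each prefix has the form $y\mapsto A(t)y$ followed by a polynomial map with bounded derivatives and inverse. Here $A(t)\in SO(3)$ depends only on coordinates read by $\psi$, and $|D^mA|\le C(\Lambda/n^2)^m$.
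\end{lemma}

\begin{proof}
Put $\theta=t_i/n^6$, so that $|\theta|\le1/n$. A rotation by $\theta$ is a product of three shears whose coefficients we may replace by Taylor polynomials of bounded degree. So it costs $C\Lambda$ gates, by commutators with $Q^\Lambda$.

Let $\mathbf x,\mathbf y$ be two infinitesimal rotations about orthogonal axes. Conjugating by $m$ rotations by $\theta$ about the third axis gives $\exp s(\cos m\theta\,\mathbf x\pm\sin m\theta\,\mathbf y)$.

For any order, $\exp s(A+B)$ and $\exp s^2[A,B]$ agree to that order with finite products of factors $\exp c_lsA$ and $\exp c'_lsB$. Indeed, a free nilpotent Lie group is generated by its two one-parameter subgroups. The first formula, with $s=O(1/n)$ and repeated $n$ times, gives rotations by multiples of $\cos m\theta$ and $\sin m\theta$.

The Fourier series of a bump in $\theta$ has bounded absolute sum, and its tail beyond frequency $n^{100}$ is $O(n^{-\infty})$. So a rotation by a bump costs $Cn^{297}$ gates.

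To multiply $D$ bumps, use the second formula with $s=n^{-1/D}$, repeated $s^{-2}$ times for each factor. This multiplies the cost by $Cn^2$. Summing the $Cn^{46}$ terms gives the bound on the length. A prefix is a rotation by a partial sum, times boundedly many unfinished factors of the same kind. This gives the bound on the derivatives.
\end{proof}

\emph{Stage 6} has one clock coordinate in each block. Its vertices other than the root have distinct nonzero clock values, which are bounded multiples of $t_6$. Every letter moves the clock to the next value. Changes of column, and the first and last letters, are pure translations.

A push is spelled as follows. Take a finite multiset $O\subset SO(3)$ that averages polynomials of sufficiently high degree as Haar measure does \cite{SZ}. We may assume that it contains $1$ and an element that turns $\Rot_{12}$ into $\Rot_{23}$.

A \emph{rotation word} contains each of the conjugates of $X^+$ and $X^-$ by $o\in O$ the same number of times. For each sign, the sets of clock values used for the different $o$ have equal moments to high degree \cite{Wright}. The occurrences are arranged in cancelling pairs, except for four. Those four form the commutator $\mathbf w$ defining $\vartheta$, or its inverse.

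The commutator of $\mathbf w$ with the shear $\mathrm{guard}\mathrel{+}=y_1$, commuted in turn with $y_3\mathrel{+}=1$, adds $\vartheta(\psi)$ to the guard. We divide the guard by $n^5$ beforehand and restore it afterwards. The whole push uses one column.

An \emph{amplifier of gain $G$} is a program of special gates that divides $b$ by $\sqrt G$ and then undoes this. For $\beta$ of type $i+1$, the word in stage $6$ consists of the following parts.
\begin{enumerate}
\item A first letter, common to all $\beta$.
\item The pushes of $S^{-1}\Phi_\beta S$.
\item One letter for each column. One of them performs $S^{-1}g_\beta S$, and the others only move the clock.
\item A letter that adds the potential $u_\beta\circ S/\kappa_i$, doubled if $i=0$ and $\beta=\mathbf F$. Its program consists of two commutators of a linear potential with a shear. Each is reordered so as to be trivial when it is not needed.
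\item If $i=0$, the \emph{probe}. This letter exchanges $b$ with a spare coordinate, up to sign. It applies the potential $f\Lambda^{-2}b(1+x_1)$, an amplifier of gain $\eta^{-2}$, and the opposite potential. It then exchanges the coordinates back. For $\beta\ne\mathbf F$, the two potentials are applied consecutively instead.
\item A final part, common to all $\beta$, containing an amplifier of gain $G_i$. Here $G_0=G_1=G_2=\delta^{-1/2}$ and $G_3=\delta^{-8/5}$.

If $i=3$, the amplifier is surrounded by the \emph{feedback}. For each monomial $V_l$ of a polynomial $V$, a letter before it applies $V_l$ and then $-V_l$ in consecutive steps. A letter after it applies $-V_l$ and then $V_l$.
\end{enumerate}
All words of a given type have the same pattern of columns and of rotation letters, and the same special gates. Therefore \emph{they contain each letter of $\A_4$ equally often}. Their common length $P$ is moderate and does not depend on the coefficients of the potentials.

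Let $\Psi_l$ denote the prefixes of $\sigma(\beta)$ in the alphabet $\A$. Call $t$ \emph{quiet} for $\beta$ if $|t|\le1$ and all pushes of $S^{-1}\Phi_\beta S$ at $t$ are at most $1$. For each $l$, the points $\Psi_l(t)$ with $t$ quiet form a set of diameter at most $Cn$.

The core $K_\alpha$ is the $n^2$-neighborhood of the union of those sets at which $\alpha$ is read. Its points stay within $C\ell_j/n$ of the centers in each stage, so the check of $\alpha$ vanishes on it. In particular, $S^{-1}K_\beta$ consists of quiet points with $|t|\le C/n$. Cores are not all empty, since $0$ is quiet for the first letter.

\subsection{Choice of the coefficients}\label{sec:coeff}
Sum the pullbacks of $\alpha^*(\chi(x/\Lambda)p_b^2)$ over the steps of the last amplifier of type $i$. Write the coefficient of $p_b^2$ as $(\mathcal K_i\chi)(\Lambda^{-1}St)$. We regard $\mathcal K_i$ as an operator on bounded holomorphic functions on the complex ball of radius $n$. It does not depend on the coefficients of the potentials.

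The weights in this sum are nonnegative for real $t$, and their total $K_i$ is comparable to $G_iL_*$. They vary by $O(K_i/n)$ in total, and $\chi$ is evaluated within $C/n$ of $0$. Hence
\[\mathcal K_i\chi/K_i=\chi(0)+O(\|\chi\|/n).\]
So the product of the four operators has an eigenfunction close to $1$. This gives functions $\chi_i=1+O(1/n)$ and numbers $K_i'$ with $\mathcal K_i\chi_i=K'_i\chi_{i+1}$. Put
\[c_0=\delta,\qquad c_{i+1}=c_iK'_i\Lambda^2/\kappa_i.\]

Take $\kappa_1=\kappa_2=\delta^{-1/2}$. To define $\kappa_0$, pull back the main term of $E_\alpha$, with $\nu=1$, along the amplifier of the probe for $\mathbf F$. At $p=0$ this gives the potential
\[-\tfrac12C(t)f^2\Lambda^{-4}(1+t_1)^2,\]
where $C(t)$ is within a factor $1+O(1/n)$ of a constant comparable to $\eta^{-2}L_*\delta$. Choose $\kappa_0$ so that $\m$ takes the value $-1$ on this potential, after it is rescaled by $S$ and multiplied by $\kappa_0$. Then $\kappa_0\delta$ and its inverse are moderate. Finally, choose $\kappa_3\approx\delta^{-11/10}$ so that $c_4=c_0$.

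Let $C_*(t)=c_3(\mathcal K_3\chi_3)(\Lambda^{-1}St)\approx\delta^{-1/10}$. Solve
\begin{equation}\label{eq:feedback}
L_*\,\partial_b\big(C_*\,\partial_b(b\,\partial_bV)\big)=P
\end{equation}
by integrating in $b$, and truncate the Taylor series of $V$. Since $C_*$ is holomorphic and nearly constant on the ball of radius $n$, a degree depending only on the exponent of $\eta$ gives relative accuracy $\eta$ on the unit ball. The coefficients of $V$ are $\lesssim\delta^{1/10}$, so its monomials are admissible special gates. The number of blocks is chosen larger than this degree.

\subsection{Forcing the words}\label{sec:forcing}
A path spelling $\sigma(\beta)$ is \emph{regular} if it has no defects and its points have the form $\Psi_l(t_l)$, where $|t_l|\le C/n$ and $t_l$ is quiet with room to spare until the pushes are over. There is one exception. Inside an amplifier, we require only that the contracted coordinate is bounded by $C$. A regular path stays in the cores.

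\begin{proof}[Proof of Proposition \ref{prop:forcing}]
Outside the amplifiers, the jumps of the path accumulate to at most $n^{O(1)}\varepsilon_0$ over a bounded number of words. We make this very small and omit it. Inside an amplifier, only the jumps of the contracted coordinate are magnified further.

We use one observation repeatedly. Suppose that the check of $\alpha\in\A_j$ is performed with all its functions at most $1/2$, while the key is fixed and the other coordinates can only increase. From $\psi_0$, the key is near $z_e$ for a unique edge $e$ labelled $\alpha$. From the $\psi_{Z,i}$, each coordinate is within $2\ell_j$ of $z_e$ when it is read. It is read in both passes. So at the \emph{midpoint} between the passes, the whole point is within $3\ell_j$ of $z_e$. Moreover $\psi_0=0$, so only the guards of the block of $e$ are pushed.

The path is bounded by $2\Lambda$, so no check function exceeds $1/2$. Thus the observation applies in stage $1$. The gate of $e$ avoids all the guards pushed at $e$, and it is Lipschitz near $z_e$. So, in the non-guard coordinates, the next midpoint is within $C\ell_1$ of the end of $e$. The centers are $n\ell_1/C$ apart, so the edges form a path in the graph. The pushed guards are small at consecutive midpoints and increase in between, so all pushes are $O(\ell_1)$.

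The letters therefore group into words $\sigma_1(\beta)$. Each performs the check of $\beta$ at its check edge and acts as $\beta$, except that it may increase guards that $\beta$ avoids. So the same argument applies in stage $2$. It confines the point to distance $Cr_2\ll\ell_1$, and hence the pushes of stage $1$ vanish.

Continue in this way through stage $4$. In stages $5$ and $6$ we do not need a Lipschitz bound. There every letter either is a translation, or leaves the clock of its block at a nonzero value that identifies the next vertex. So the path splits into words $\sigma(\beta)$. Its offset $t$ from the centers of stage $6$ is at most $3\ell_6$ at the midpoints of that stage.

Each word acts on $t$ as $S^{-1}\Phi_\beta S$, with two provisos. Guards of columns avoided by the current operation may increase. Also, each amplifier may change one coordinate, and these coordinates are distinct and are not changed again before they are next read.

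The pushes of $S^{-1}\Phi_\beta S$ are at most $6\ell_6\ll n^5$. So the observation applies to the check of stage $1$ of the next type, and it gives $|t|\le C/n$ at its midpoints. Between two such midpoints the pushed guards are avoided by $g_\beta$ and only increase. So these pushes are at most $C/n$.

Now proceed operation by operation from such a midpoint. As long as $|t|\le C/n$ and the push is small, the point stays in the cores, and no guard of a column increases. The change made by an amplifier is also at most $C/n$, because that coordinate is small at the next reading. Inside the amplifier it is bounded: follow the contraction forwards and the expansion backwards. This proves regularity.

The cuts are the visits to the root, so they are periodic for a closed path.
\end{proof}

\section{Renormalization}\label{sec:renorm}
\subsection{Composition of kicks}
We compose costs by taking stationary values over the intermediate variables. For consecutive kicks the stationary equations are
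\[x_{l+1}=x_l-\partial_pE_l,\qquad p_{l-1}=p_l-\partial_xE_l.\]
So the composite has error $\sum E_l$ plus second-order terms, each containing a derivative in $p$. Suppose that the potentials, displacements and compliances are smooth and have small sizes $\varphi,v,c$. Then, up to moderate factors, the second-order terms in these three components are bounded by
\begin{equation}\label{eq:second}
\varphi(v+c\varphi),\qquad v^2+c\varphi,\qquad c(\varphi+v+c).
\end{equation}
Moving a kick backwards across a gate $\gamma$ replaces $E$ by $\gamma^*E$, up to terms quadratic in the displacement. These rules hold for any fixed number of derivatives, with the same exponents.

\subsection{Proof of Proposition \ref{prop:renorm}}
We first compute the stationary value of $\sigma(\beta)$ on $S^{-1}K_\beta$. We use \emph{output units}, in which the position is $St$ and costs are multiplied by $\kappa_i$. Primes denote quantities in these units.

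\emph{Step 1: smoothing.} The stationary paths lie in sets of diameter $Cn$ and have $|p|,|\xi|\le1/n$. In each step, replace $\tilde\varphi,\tilde v,\Gamma,Z$ by their Taylor polynomials at a point of that set, with $p=\xi=\xi'=0$. Since the norms use the variable $x/n^2$, this changes the costs, and hence the stationary values, by negligible terms.

Inside a rotation letter the clock of stage $6$ is contracted. So there we can use the same Taylor polynomials for all its occurrences in a rotation word. We absorb the part of $Z$ independent of $\xi,\xi'$ into the other terms, and postpone the rest to Step 5.

\emph{Step 2: the letters of $\A_4$.} Remove from $v_\alpha$ the element of $\B$ with divergence $\dv v_\alpha-\tau$, and apply Proposition \ref{prop:cancel}. Remove $\cob W$ by a change of coordinates and a potential $w$. Since $\m=0$, each occurrence of $\gamma\in\A_4$ becomes its exact gate, preceded by a kick. The error of that kick consists of
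\[\mathrm{const}_\gamma-L_*\tau\,b\,p_b,\]
the sum of the pulled-back compliances, and a remaining displacement and potential. By \eqref{eq:second} and $\varphi\le n^{O(1)}f$, the last two are bounded by
\begin{equation}\label{eq:rho}
\rho_v=n^{O(1)}(\tilde v+\Delta+v^2+c_if),\qquad\rho_\varphi=n^{O(1)}(\tilde\varphi+\varphi v+f\rho_v).
\end{equation}

We also follow the divergence. The gates preserve volume, so to first order it adds along a word exactly as a potential does. Apply Proposition \ref{prop:cancel} to the potentials $\dv v_\alpha-\tau$. Their sum over $\gamma$ is a coboundary, plus a constant, plus a multiple of $u_\gamma$ with coefficient $\lesssim\Delta$. A further change of coordinates, by an element of $\B$, removes the coboundary. Over $\sigma(\beta)$ the multiples of $u_\gamma$ add up to $\lesssim\Delta/\kappa_i$.

The compliance of a step contributes at most $Cc_i(|p|+|\partial_xp|)$ to the divergence, where $p(x)$ is the momentum along the stationary path.

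All words contain each letter of $\A_4$ equally often. So the constants in the potential add up to a number independent of $\beta$, which gives $\lambda$. The constants in the divergence do the same, which gives $\tau'$.

\emph{Step 3: the first-order sum is smooth.} Call a term \emph{smooth} if it extends to $|t|\le1$ with the derivative bounds appropriate to its size. On the core, the rotation letters are the identity up to negligible terms. So the only prefixes that are not smooth are those inside a rotation letter.

Fix one step of such a letter, and consider its potential and displacement. Up to negligible terms they are polynomial in $y$ and in the contracted clock. They are the same in all occurrences, where they are pulled back by $y\mapsto A(t)oy$. By the equality of the moments and the choice of $O$, the sum over the occurrences is a sum of integrals over $o\in SO(3)$.

The substitution $o\mapsto A^{-1}o$ removes $A$ from these integrals, with one exception. The derivative of $A$ contributes the field
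\[-\int o^{-1}A^{-1}(\partial_vA)\,oy\,do\]
in the $y$-direction, where $v$ is evaluated at $Aoy$. This field is $SO(3)$-equivariant and tangent to spheres, so it is zero. Hence the sum equals the same expression with $A=I$, which is smooth.

Parts (3)--(6) of the word have smooth prefixes, and we compose them first into a single smooth kick. We then define $\varphi',v'$ as the Taylor polynomials of the smooth first-order sum. The remainder is negligible because $|t|\le C/n$. The second-order terms give $\tilde\varphi',\tilde v'$. Lemma \ref{lem:program} bounds their derivatives in the required units.

An amplifier multiplies displacements by at most $\sqrt G$ and commutes with $b\partial_b$. Apart from the probe and the feedback, we therefore obtain
\begin{equation}\label{eq:recursion}
\begin{gathered}
v'\lesssim|\tau|+\sqrt{G_i}\,\rho_v+c_{i+1},\qquad\varphi'\lesssim\kappa_i\rho_\varphi+v',\\
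\tilde\varphi'\lesssim\varphi'(v'+c_{i+1}),\qquad\tilde v'\lesssim v'^2+c_{i+1}\varphi',\\
\Delta'\lesssim\tilde v+v^2+c_if+\Delta/\kappa_i+\tilde v'.
\end{gathered}
\end{equation}
Also $|\tau'|\le n^{O(1)}(|\tau|+\Delta)$.

The compliance is dominated by the coefficient of $p_b^2$ in the last amplifier. By Section \ref{sec:coeff}, the main term of $E_\alpha$ produces the main term of the next type, with the same $\nu$. The terms $\Gamma_\alpha$ produce a coefficient that is $O(\eta c_{i+1})$ and varies by $O(\eta c_{i+1}/n)$. We absorb its constant part by changing $\nu$ by $O(\eta)$.

All other compliance terms are smaller than $c_{i+1}$ by a factor $\lesssim G_i^{-1/2}$, or by the last factor in \eqref{eq:second}. So $\|\Gamma'\|\le\eta c_{i+1}$.

Finally, we multiply $\kappa_i$ by the factor that makes $\m(\varphi',v')=0$. If $\m'$ is the value before this correction, then the factor is $1/(1+\m')$, and $\nu$ is multiplied by $1+\m'$.

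\emph{Step 4: the four types.}

\emph{From type $0$.} Here $\rho_v\le n^{O(1)}\eta^{3/2}\delta$ and $\rho_\varphi\le n^{O(1)}\eta^{7/2}\delta$. The momentum in the probe is at most $n^{O(1)}\eta$. The potential that it produces has size $\eta^2\delta$, up to moderate factors.

The other potentials come from $\rho_\varphi$, from $\Gamma$, from the momentum times $\rho_v$, and from $f\tau$. They are smaller by a factor $n^{O(1)}\eta^{1/2}$. The doubled potential of $\mathbf F$ contributes $1$ to $\m'$, and the probe contributes $-\nu$. Therefore
\[\nu'=\nu(2-\nu)+O(n^{O(1)}\eta^{1/2}),\]
and $|\nu'-1|\le n^{O(1)}\eta^{1/2}$ because $(\nu-1)^2\le\eta^{2/3}$.

We also get $\varphi'\le n^{O(1)}f$. The probe contributes at most $n^{O(1)}\eta\delta$ to the divergence. With $v'\lesssim\delta^{-1/4}\delta$, formulas \eqref{eq:recursion} give the rest of row $1$.

\emph{From type $1$.} Here $\rho_v\lesssim\delta$ and $\rho_\varphi\lesssim\delta^{3/4}$. Formulas \eqref{eq:recursion} give row $2$.

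\emph{From type $2$.} Here $\rho_v\lesssim\delta^{3/2}$ and $\rho_\varphi\lesssim\delta$. We obtain row $3$. In this case and the previous one, $\m'\lesssim\delta^{1/4}$.

\emph{From type $3$.} Here $\rho_v,\rho_\varphi\lesssim\delta^{3/2}$. Between the gates $V_l$ and $-V_l$ there is one kick with displacement $L_*\tau\,b\partial_b$. So the feedback creates the potential
\[\Theta=-L_*\tau\,b\,\partial_bV\]
before the amplifier, and $-\Theta$ after it, with $\kappa_3\Theta\lesssim1$.

The compliance of the amplifier converts this pair into the displacement $\nu'C_*(1+O(\eta))\,\partial_b\Theta$ in the direction $b$. By \eqref{eq:feedback}, its divergence is $-\nu'P\tau(1+O(\eta))$. The letters themselves contribute $P\tau$. The other contributions to the divergence are $\lesssim\delta^{1.4}$. Hence
\[|\tau'|\le n^{O(1)}\eta^{1/2}\eta^{3/4}\delta\le\eta^{3/4}\delta,\qquad\Delta'\le n^{O(1)}\eta\,\eta^{3/4}\delta\le\eta^{3/2}\delta.\]

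The further potentials created by the feedback are $\lesssim\delta^{0.6}$ in output units. So \eqref{eq:recursion} gives
\[\varphi'\lesssim\delta^{0.4},\qquad v'\lesssim\delta^{0.7},\qquad\tilde\varphi'\lesssim\delta^{1.1},\qquad\tilde v'\lesssim\delta^{1.4}.\]
Also $|\nu'-1|\le n^{O(1)}\eta^{1/2}\le\eta^{1/3}$. These bounds lie strictly within row $0$, which closes the cycle.

\emph{Step 5: the variable $\xi$.} The postponed terms have size $O(\zeta)$. To first order, their effect is their value on the stationary path found above. The second-order effect is $O(\zeta^2\delta^{-O(1)})\ll\zeta$. The interior $\xi_l$ vanish on that path, so only the first and last steps contribute.

These two steps are common to all $\beta$. Their positions and momenta are functions of $x_0$, respectively $x_P$, independent of $\beta$ up to terms $\lesssim1/\kappa$. So the effect is
\[A(x_0,\xi_0)+B(x_P,\xi_P),\]
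plus a remainder $\lesssim\zeta(|\xi_0|+|\xi_P|)/\kappa$.

We absorb $(A-B)/2$ into $w$. By the Morse lemma with parameters, $\xi^2+A+B=\bar\xi^2/\kappa+O(\zeta^2)$ in a new variable $\bar\xi$. In output units the remainder is $\lesssim\zeta/\sqrt\kappa$. Together with all the negligible terms, it forms a new $Z'$ of norm less than $\zeta$. This defines $h'$.

\emph{Step 6: stationary values are minima.} Suppose $|\partial_p^2E|\le c$ and $|p|\le1/2$. Varying $p$ in the supremum shows that a kick costs at least its value at $p$, plus
\[\min(|\Xi|^2/2c,\ |\Xi|/4),\qquad\Xi=x'-x+\partial_pE.\]
Add a function of $x'$ with gradient at most $1/n$ and Hessian much smaller than $1/c$. Then the sum is minimized at its stationary point. In the variable $\xi'$, the term $\xi'^2$ dominates the derivatives of size $O(\zeta)$.

Fix $|p|\le1$ in output units, and apply this backwards along a regular path, adding at each step the stationary value of the rest of the word. Its gradient is at most $1/n$. Its Hessian is $\lesssim1+G_i/\kappa_i$, which is much smaller than $1/c_i$.

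These functions are defined near the points of the path, except possibly inside an amplifier. There we first apply the argument within each letter of $\A_4$, which gives the kicks of Step 2 on a ball of radius $Cn$. We then extend these kicks, and the stationary value that follows the amplifier, to all values of the contracted coordinate with the same bounds. The backward induction then proceeds unchanged.

Taking the supremum over $p$ gives the inequality of the proposition on the core. The stationary path gives the statement about equality, and it stays in the cores.

If the initial point is quiet but outside the core, we repeat the computation with linear functions of the final point and without the averaging of Step 3. The word differs from $S^{-1}\Phi_\beta S$ by an error of uniform norm at most $n^{O(1)}f\ll\eta$. This gives the cost prescribed off the core in Definition \ref{def:system}. \qed

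\end{document}
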